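# Twistor Hecke eigensheaves over the whole Hitchin base

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C$ be a compact Riemann surface of genus at least two and $G$ a complex semisimple group. We place the Hecke eigensheaves on the stack of $G$-bundles in a flat algebraic family over the moduli of stable $\lambda$-connections for the Langlands dual group. At $\lambda=0$ this family is a maximal Cohen–Macaulay extension of the Poincaré line bundle to all Hitchin fibers, including the nilpotent cone. Along every twistor line it is Mochizuki's pure twistor $\mathcal D$-module. This proves the conjecture of Donagi and Pantev relating geometric Langlands to non-abelian Hodge theory, and extends it from generic eigenvalues to all irreducible ones.

## 1. Introduction

Donagi and Pantev proposed in [DP09] that the geometric Langlands correspondence is the duality of Hitchin systems, seen through non-abelian Hodge theory. Their memoir [DP22] tests this on $\mathbb P^1$ with five marked points, as evidence for a statement about arbitrary groups and curves.

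We prove the unramified statement for all semisimple groups, all curves of genus at least two, and every irreducible eigenvalue. Even to formulate this, one needs the Fourier–Mukai transform of a point on an arbitrarily singular Hitchin fiber. We construct that transform at the same time.

### 1.1 The conjecture

Fix a smooth connected projective complex curve $C$ of genus $g\ge2$ and a theta characteristic on it. Let $G$ be a connected semisimple group with Langlands dual $\check G$. We use the following stacks.

- $\mathrm{Bun}$ is the stack of $G$-bundles. It is smooth of dimension $d=(g-1)\dim G$, with canonical bundle $K$.
- $\pi:\mathrm{Higgs}=T^*\mathrm{Bun}\to\mathrm{Bun}$ is the stack of all $G$-Higgs bundles. It is a local complete intersection of dimension $2d$, and the Hitchin map $h:\mathrm{Higgs}\to B$ is flat [BD].
- $\mathrm{Flat}$ is the stack of flat $\check G$-bundles. A flat bundle is *irreducible* if it has no flat reduction to a proper parabolic subgroup.
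- $\lambda:\mathrm{Hod}\to\mathbb A^1$ is the smooth Deligne–Mumford stack of $\check G$-bundles with a stable $\lambda$-connection [Si]. Its fiber over $1$ is the irreducible locus of $\mathrm{Flat}$. Its fiber over $0$ is the stack $M$ of stable $\check G$-Higgs bundles, with flat Hitchin map $M\to B$.

Put $Z=\mathrm{Higgs}\times_BM$. A superscript $\diamond$ denotes restriction to the dense open set $B^\diamond\subset B$ of sections transversal to the discriminant. Over $B^\diamond$ the two Hitchin fibrations are dual [DP12], [CZ]. Thus $Z^\diamond$ carries a Poincaré line bundle $\mathcal L$, and its fiber $\mathcal L_E$ is the Fourier–Mukai transform of the point $E\in M^\diamond$.

Non-abelian Hodge theory on $C$ attaches to an irreducible $\sigma\in\mathrm{Flat}$ a holomorphic *twistor line*
$$\ell_\sigma:\mathbb C\to\mathrm{Hod},\qquad \ell_\sigma(1)=\sigma,\qquad \ell_\sigma(0)=E .$$
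Every $E\in M$ arises in this way.

On the other side, $\sigma$ has a Whittaker normalized Hecke eigensheaf $\mathcal F_\sigma$, which is a semisimple regular holonomic $\mathcal D$-module on $\mathrm{Bun}$. Mochizuki's theory extends it to a family $\mathrm{Tw}(\mathcal F_\sigma)$ depending holomorphically on $\lambda\in\mathbb C$. The member at $\lambda=0$ is a coherent sheaf $\mathrm{Dol}(\mathcal F_\sigma)$ on $\mathrm{Higgs}$.

Donagi and Pantev made two predictions.

1. *Classical limit* [DP12, §2]. As $\lambda\to0$ in $\mathrm{Hod}$, eigensheaves degenerate to Fourier–Mukai transforms of points.
2. *Non-abelian Hodge theory* [DP09], [DPS, Conjecture 1.2]. For general $\sigma$, the sheaf $\mathrm{Dol}(\mathcal F_\sigma)$ is $\mathcal L_E$, up to a normalizing twist.

### 1.2 Literature

Besides [DP22], the second prediction was proved by Donagi, Pantev and Simpson [DPS] in rank two, for general eigenvalues. They analyze genus two in detail, and reach higher genus by following Drinfeld's construction through non-abelian Hodge theory.

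Cohen–Macaulay extensions of $\mathcal L$ were constructed by Arinkin [A] for integral spectral curves and by Melo, Rapagnetta and Viviani [MRV] for reduced ones. For general groups, Li [Li] extends $\mathcal L$ to loci where one of the two Higgs fields is regular. Pădurariu and Toda [PT] formulated a Dolbeault Langlands equivalence over all of $B$, and Toda [To] proved cases of it in type A.

The geometric Langlands equivalence is a theorem [GR], [GLC], and we use it as an input.

### 1.3 Our results

We call a module over the ring of $\lambda$-differential operators an *$\mathcal R$-module* (see §2.1).

**Theorem 1.** *There is an algebraic, $\mathbb G_m$-equivariant, coherent $\mathcal R$-module $\mathcal P$ on $\mathrm{Bun}$, parametrized by $\mathrm{Hod}$ and flat over it, with the following properties.*

**(a)** *For every irreducible $\sigma$ we have $\mathcal P_\sigma\cong\mathcal F_\sigma$ and $\ell_\sigma^*\mathcal P\cong\mathrm{Tw}(\mathcal F_\sigma)$.*

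**(b)** *The restriction $\mathcal P^{\rm Dol}=\mathcal P|_{\lambda=0}$ is a maximal Cohen–Macaulay sheaf on $Z$. It is flat over $M$ and over the smooth locus of $\mathrm{Higgs}$.*

**(c)** *On $Z^\diamond$ it is a Poincaré line bundle. Precisely, for $E\in M$ over $b\in B^\diamond$,*
$$\mathcal P_E\cong\mathcal L_E\otimes\mathcal N,$$
*where the line bundle $\mathcal N$ on $h^{-1}(b)$ depends only on the connected component of $M_b$ containing $E$. For the component meeting the Hitchin section, which is all of $M_b$ if $G$ is adjoint, $\mathcal N^{\otimes2}\cong\pi^*K^{-1}$.*

Section 6.2 shows that $\mathcal P^{\rm Dol}$ is essentially the only such extension, unless $g=2$ and $G$ has a factor of type $A_1$. Its fibers are therefore the natural Fourier–Mukai transforms of points on singular Hitchin fibers.

**Theorem 2.** *Let $\sigma$ be any irreducible flat $\check G$-bundle and $E$ its Higgs bundle. Then*
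$$\boxed{\ \mathrm{Dol}(\mathcal F_\sigma)\cong\mathcal P_E\ }$$
*on the whole stack $\mathrm{Higgs}$. In particular, over the very stable locus of $\mathrm{Bun}$, the local system $\mathcal F_\sigma$ corresponds under non-abelian Hodge theory to the Higgs bundle $\pi_*\mathcal P_E$.*

The proof also settles a question of Gaitsgory and Raskin.

**Theorem 3.** *For every irreducible $\sigma$, the characteristic cycle of $\mathcal F_\sigma$ is the cycle of the scheme $h^{-1}(0)$.*

Theorem 3 was proved in [GR] for $\sigma$ in the neutral component of $\mathrm{Flat}$, and by Rayan [Ra] for central quotients of $SL_n$.

We do not prove that $\mathcal P^{\rm Dol}$ induces an equivalence of categories. We also do not compute parabolic weights along the wobbly divisor or treat ramified eigenvalues.

### 1.4 In more detail

The main step is a finite formula for $\mathcal F_\sigma$. We cut out the point $\sigma$ by a section of a vector bundle on a projective fibration over $\mathrm{Flat}$. The Koszul complex of this section can be written in terms of Hecke functors. Applied to a Whittaker sheaf, it expresses $\mathcal F_\sigma$ through a single projective direct image.

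The formula is algebraic in $\sigma$ and makes sense for all $\lambda$-connections. On a twistor line it involves only mixed twistor modules. Mochizuki's strictness and duality theorems then control its value at $\lambda=0$, however singular the Hitchin fiber is.

Several ideas are borrowed. The formula is a finite substitute for Beilinson's spectral projector [AGKRRV], in the spirit of the averaging functors of [FGV] and of Markman's description of the diagonal [Ma]. Obtaining Cohen–Macaulay sheaves from Hodge modules goes back to Saito, and Ginzburg [Gi] applied it to commuting varieties. Ben-Zvi and Nadler [BZN] anticipated a twistor form of geometric Langlands. The covector calculation in §5.2 follows Nadler and Yun [NY].

### 1.5 Organization

Section 2 recalls twistor modules and proves a flatness criterion. Section 3 collects the input from geometric Langlands. Section 4 constructs $\mathcal P$, and Section 5 computes its generic fiber at $\lambda=0$. Section 6 completes the proofs.

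## 2. Twistor objects

### 2.1 $\mathcal R$-modules

Let $X$ be a smooth variety of dimension $n$, and $S$ a scheme of finite type with a function $\lambda$. Let $\mathcal R$ be the $\mathcal O_{X\times S}$-algebra generated by the vector fields on $X$, subject to
$$\xi f-f\xi=\lambda\,\xi(f),\qquad \xi\eta-\eta\xi=\lambda\,[\xi,\eta].$$
Let $\mathcal G$ be an $\mathcal R$-module and $t\in S$ a closed point. If $\lambda(t)\ne0$, the fiber $\mathcal G_t$ is a $\mathcal D$-module. If $\lambda(t)=0$, it is a sheaf on $T^*X$. Fibers of complexes are always derived.

The order filtration has $\operatorname{gr}\mathcal R=\mathcal O_{T^*X\times S}$. Call a coherent $\mathcal G$ *holonomic* if, for a good filtration, $\operatorname{gr}\mathcal G$ is supported on $\Sigma\times S$ with $\Sigma\subset T^*X$ conic and isotropic. Each fiber then has a characteristic cycle $\mathrm{CC}(\mathcal G_t)$, the $n$-dimensional cycle of $\operatorname{gr}(\mathcal G_t)$. It is additive in exact sequences.

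Smooth pullback $p^*$ and projective direct image $q_+$ are defined as for $\mathcal D$-modules. They commute with derived base change in $S$ and with analytification. They preserve holonomicity of cohomology modules, by Kashiwara's estimate. If $\lambda=0$ and $q:Y\to X$ is smooth, then
$$q_+\mathcal G=Rq_*\big(L\varpi^*\mathcal G\otimes\omega_q\big),\qquad \varpi:q^*T^*X\hookrightarrow T^*Y. \tag{2.1}$$

On a smooth stack these notions are defined by smooth descent, and all assertions are checked on quasi-projective charts. At $\lambda=0$ one obtains sheaves on the cotangent stack.

### 2.2 Mochizuki's theorems

By a *twistor module* we mean an algebraic mixed twistor $\mathcal D$-module whose weight graded pieces are regular and purely imaginary. It has an underlying analytic $\mathcal R$-module over the $\lambda$-line $\mathbb C$. We use the following results of Sabbah and Mochizuki; see [Sa], [Mo07] and [Mo15, Chapters 7, 11, 13, 14].

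**(T1)** Twistor modules form an abelian category. The underlying $\mathcal R$-module is flat over $\mathbb C$. Passing to it, or to its fiber at $\lambda=1$, is exact and faithful.

**(T2)** The fiber at $1$ is an equivalence from pure twistor modules of any fixed weight to semisimple regular holonomic $\mathcal D$-modules. We write $\mathrm{Tw}(\mathcal F)$ for the $\mathcal R$-module corresponding to $\mathcal F$, and $\mathrm{Dol}(\mathcal F)$ for its fiber at $0$. Where $\mathcal F$ is a local system, $\mathrm{Dol}(\mathcal F)$ is the Higgs bundle of its tame purely imaginary harmonic metric.

**(T3)** Twistor modules, and their purity, are preserved by the following operations:

- smooth pullback;
- the functors $H^iq_+$ for projective $q$;
- tensor product with the pullback of a harmonic bundle on a projective variety;
- duality.

These induce the corresponding operations on $\mathcal R$-modules. In particular, the derived dual of the underlying $\mathcal R$-module lies in one degree and is flat over $\mathbb C$.

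**(T4)** The Rees module of a mixed Hodge module underlies a twistor module, functorially.

By (T1) and (T3), $\mathrm{Dol}$ commutes with $p^*$ and with $H^iq_+$. Specializing duality to $\lambda=0$ shows that $\mathrm{Dol}(\mathcal F)$ is Cohen–Macaulay of pure dimension $n$, and that
$$\mathrm{Dol}(\mathbb D\mathcal F)\cong(-1)^*\,\mathcal Ext^n(\mathrm{Dol}(\mathcal F),\mathcal O)\otimes K_X^{-1}. \tag{2.2}$$
Here $-1$ acts on the cotangent fibers. By (T2) and (T3), $\mathrm{Tw}$ and $\mathrm{Dol}$ descend to stacks.

### 2.3 A flatness criterion

**Lemma 2.1.** *Let $\mathcal G$ be a coherent $\mathcal R$-module.*

1. *If $\mathcal G_t=0$ for all closed points $t$, then $\mathcal G=0$.*
2. *Let $S$ be a smooth connected curve, algebraic or analytic. If $\mathcal G$ is holonomic and flat over $S$, then $\mathrm{CC}(\mathcal G_t)$ is independent of $t$.*
3. *Let $S$ be smooth and connected and $\mathcal G$ holonomic. Suppose that $\mathrm{CC}(\mathcal G_t)$ is independent of $t$, and that every nonzero submodule of every $\mathcal G_t$ has nonzero characteristic cycle. Then $\mathcal G$ is flat over $S$.*

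**Proof.** The assertions are local, so in the algebraic case we take $X$ and $S$ affine.

(1) Suppose $\mathcal G\ne0$, and let $\mathfrak p\subset\mathcal O_S$ be a minimal prime over its annihilator. Then $\mathcal G/\mathfrak p\mathcal G$ is nonzero at $\mathfrak p$. Generic freeness, applied to its associated graded, makes it free and nonzero over a dense open subset of $V(\mathfrak p)$. So some closed fiber is nonzero.

(2) Let $z$ be a local parameter at $t$. The spectral sequence of the filtered complex $\mathcal G\xrightarrow{z}\mathcal G$ shows that $\mathrm{CC}(\mathcal G_t)$ is the cycle of the cokernel of $z$ on $\operatorname{gr}\mathcal G$, minus the cycle of its kernel. If the $(n+1)$-dimensional cycle of $\operatorname{gr}\mathcal G$ is $\sum m_i[\Sigma_i\times S]$, this difference is $\sum m_i[\Sigma_i]$.

(3) First let $S$ be a curve, and let $\mathcal G'\subset\mathcal G$ be the $\mathcal O_S$-torsion submodule. The flat module $\mathcal G/\mathcal G'$ has the same general fiber as $\mathcal G$. By (2), it has the same characteristic cycle at every $t$. So $\mathcal G'_t$ is a submodule of $\mathcal G_t$ with zero cycle, and it vanishes. By (1), $\mathcal G'=0$.

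For general $S$, it follows that the pullback of $\mathcal G$ to any smooth curve is flat. Let $\mathfrak m$ be the ideal of $t$, and consider the surjection
$$\operatorname{Sym}^k(\mathfrak m/\mathfrak m^2)\otimes\mathcal G_t\longrightarrow\mathfrak m^k\mathcal G/\mathfrak m^{k+1}\mathcal G .$$
An element of its kernel is a $\mathcal G_t$-valued polynomial on the tangent space at $t$. Restricting to a curve with tangent vector $v$ shows that this polynomial vanishes at $v$. Hence the map is bijective, and $\mathcal G/\mathfrak m^k\mathcal G$ is flat over $\mathcal O_S/\mathfrak m^k$ for all $k$.

Now let $I\subset\mathcal O_S$ be an ideal and put $\mathcal G''=\ker(I\otimes\mathcal G\to\mathcal G)$. The Artin–Rees lemma holds for centrally generated ideals of the noetherian ring $\mathcal R$. As in the usual local criterion for flatness, it gives $\mathcal G''=\mathfrak m\mathcal G''$. This holds for every $t$, so $\mathcal G''=0$ by (1). $\square$

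## 3. Hecke eigensheaves

### 3.1 Input from geometric Langlands

The theta characteristic identifies half-twisted and ordinary $\mathcal D$-modules on $\mathrm{Bun}$. Let $T\subset G$ be a maximal torus and $N$ a maximal unipotent subgroup normalized by it. Let $\mathrm{Bun}_N^\omega$ be the stack of Borel bundles whose $T$-bundle is identified with $\check\rho(\omega_C)$. The object $\mathrm{Poinc}$ is the $!$-direct image, along $\mathrm{Bun}_N^\omega\to\mathrm{Bun}$, of the exponential of the Whittaker character.

**(L1) Spectral action** [GR, §1]. For a finite set $I$, let $\mathrm{Rep}(\check G)_{C^I}$ be the factorization category of representations. It contains objects $U\otimes\mathcal J$, for $U\in\mathrm{Rep}(\check G^I)$ and $\mathcal J$ a $\mathcal D$-module on $C^I$, together with the fusion isomorphisms along diagonals. It acts on $\mathcal D$-modules on $\mathrm{Bun}$ by Hecke functors followed by integration over $C^I$. This action factors through an action $\star$ of $\mathrm{QCoh}(\mathrm{Flat})$, by way of the functor
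$$\mathrm{Loc}(U\otimes\mathcal J)=R\Gamma_{\rm dR}(C^I,U_\tau\otimes\mathcal J),$$
where $\tau$ is the universal flat bundle.

**(L2) The equivalence** [GR], [GLC]. There is a $\mathrm{QCoh}(\mathrm{Flat})$-linear equivalence $\mathbb L$ from $\mathcal D$-modules on $\mathrm{Bun}$ to $\mathrm{IndCoh}_{\rm Nilp}(\mathrm{Flat})$. Up to shift, it sends $\mathrm{Poinc}$ to $\mathcal O$. Objects supported at irreducible points correspond to cuspidal $\mathcal D$-modules.

**(L3) Eigensheaves** [GR, Theorem 6.1.3]. For irreducible $\sigma$, let $\mathcal O_\sigma$ be the direct image of $\mathbb C$ under $\sigma:\mathrm{pt}\to\mathrm{Flat}$. After a shift independent of $\sigma$, the object $\mathcal F_\sigma=\mathcal O_\sigma\star\mathrm{Poinc}$ is a single regular holonomic $\mathcal D$-module with nilpotent singular support. Under the finite group $\operatorname{Aut}(\sigma)$ it decomposes as $\bigoplus_\chi\chi\otimes\mathcal F_{\sigma,\chi}$, where $\chi$ runs over the irreducible representations and each $\mathcal F_{\sigma,\chi}$ is simple.

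**(L4) Characteristic cycles.** The cycle $\mathrm{CC}(\mathcal F_\sigma)$ is locally constant in irreducible $\sigma$ [GR, Theorem 6.2.2]. The component of $h^{-1}(0)$ meeting the Hitchin section occurs in it with multiplicity one. This follows from the index formula [FR, Theorem 6.1.2.1], because the Whittaker coefficient of $\mathcal F_\sigma$ is a line; see also [Ra, §2.3].

### 3.2 A Whittaker Hodge module

It is convenient to replace $\mathrm{Poinc}$ by a single mixed Hodge module. For Hodge modules on stacks see [Tu].

**Lemma 3.1.** *There is a mixed Hodge module $\mathcal W$ on $\mathrm{Bun}$ and a map from a shift of $\mathrm{Poinc}$ to $\mathcal W$ whose cone is killed by $\mathcal O_\sigma\star-$ for every irreducible $\sigma$.*

**Proof.** Factor the map defining $\mathrm{Poinc}$ as
$$\mathrm{Bun}_N^\omega\longrightarrow\mathrm{Bun}_N^\omega/T\xrightarrow{\ i\ }\mathrm{Bun}.$$
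The map $i$ is a closed embedding into the Harder–Narasimhan stratum of type $\nu_0=(2g-2)\check\rho$.

The direct image of the exponential under the first map is a smooth pullback from $\mathbb A^l/T$, where $l$ is the rank and $T$ acts through the simple roots. Let $a:T\to\mathbb A^l$ be given by the simple roots. On $\mathbb A^l$, the object in question is the Fourier transform of $a_!\mathcal O_T$, up to shift.

Now $a_!\mathcal O_T$ is a sum of external products of $!$-extended Kummer modules. The Fourier transform exchanges the $!$-extension of $z^c$ with the $*$-extension of $z^{-c}$. So the transform is $a_*\mathcal O_T$, which is an equivariant mixed Hodge module. Thus $\mathrm{Poinc}$ is a shift of $i_!\mathcal W'$ for a mixed Hodge module $\mathcal W'$. The complex $i_!\mathcal W'$ lies in degrees $\le0$, and we put $\mathcal W=H^0(i_!\mathcal W')$.

The cone $\mathcal C$ of $i_!\mathcal W'\to\mathcal W$ is supported on strata of types $\nu>\nu_0$. For such $\nu$, the difference $\nu-\nu_0$ is a nonzero nonnegative combination of simple coroots. Hence $\langle\alpha,\nu\rangle>2g-2$ for some simple root $\alpha$.

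Cuspidal objects have zero $!$-restriction to such strata [DG, Proposition 1.4.6 and its proof]. Indeed, for the maximal parabolic of $\alpha$, the stratum is a unipotent gerbe over the corresponding stratum for the Levi subgroup, so the restriction is a constant term. Therefore $R\mathrm{Hom}(\mathcal C,\mathcal F_\sigma)=0$. By (L2), the fiber of $\mathbb L(\mathcal C)$ at the smooth point $\sigma$ vanishes. So $\mathcal O_\sigma\star\mathcal C=0$. $\square$

## 4. A finite projector

### 4.1 Equations for a flat bundle

Choose a faithful representation $V$ of $\check G$, defined over $\mathbb Q$. Let $\overline G$ be the closure of $\{[1:\gamma]:\gamma\in\check G\}$ in the space of lines $\mathbb P(\mathbb C\oplus\operatorname{End}V)$. The group $\check G\times\check G$ acts on $\overline G$. Put
$$U=(\mathbb C\oplus\operatorname{End}V)^*,\qquad A_k=H^0(\overline G,\mathcal O(k)),\qquad r=2g\dim U .$$
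Let $\Omega$ be the kernel of $U\otimes\mathcal O_{\overline G}\to\mathcal O(1)$. Fix $m$ so large that
$$H^{>0}(\overline G,\mathcal O(m+k))=H^{>0}(\overline G,\Omega^{\otimes k}(m))=0\qquad(0\le k\le r). \tag{4.1}$$

Choose distinct points $x,y\in C$. Let $\mathcal J$ be the extension of the constant Hodge module from $C-\{x,y\}$, by $*$ at $x$ and by $!$ at $y$. The residue at $x$ gives an exact sequence
$$0\to\mathcal J'\to\mathcal J\to\delta_x\to0. \tag{4.2}$$

Fix an irreducible $\sigma$ and let $\tau$ vary in $\mathrm{Flat}$. The flat bundle $U_{\tau,\sigma}$ is dual to $\mathcal O\oplus\mathcal Hom(V_\tau,V_\sigma)$. The complex
$$\mathbb E=R\Gamma_{\rm dR}(C,\mathcal J\otimes U_{\tau,\sigma})$$
is dual to the relative cohomology $H^1(C-y,\,x;\,U_{\tau,\sigma}^*)$, and the other relative cohomology groups vanish. So $\mathbb E$ is a vector bundle of rank $r$ on $\mathrm{Flat}$.

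Let $f:\mathrm{Flat}'\to\mathrm{Flat}$ be the fibration with fiber $\overline G$ associated with $\tau_x\times\sigma_x$. On it, the residue defines a map
$$\beta:\mathbb E\to(U_{\tau,\sigma})_x\to\mathcal O(1).$$
Place its source and target in degrees $0$ and $1$, and form the direct image of the Koszul complex:
$$\kappa_\sigma=Rf_*\Big(\textstyle\bigwedge^r\big[\mathbb E\xrightarrow{\beta}\mathcal O(1)\big]\otimes\mathcal O(m)\Big).$$

**Lemma 4.1.** *The complex $\kappa_\sigma$ lies in degrees $0,\dots,r$. Its cohomology sheaves are finite sums of copies of $\mathcal O_\sigma$. Moreover $H^r(\kappa_\sigma)\cong\mathcal O_\sigma$, compatibly with $\operatorname{Aut}(\sigma)$.*

**Proof.** The dual of the residue is the connecting map
$$(U_{\tau,\sigma}^*)_x\to H^1(C-y,\,x;\,U_{\tau,\sigma}^*).$$
Therefore $\beta$ vanishes at a point $[c:u]$ exactly when $u$ extends to a flat homomorphism $V_\tau\to V_\sigma$ over $C-y$, or equivalently over $C$. The same holds for points with values in Artin rings.

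Suppose that $c=0$ at a complex zero of $\beta$. By the Cartan decomposition of $\check G((z))$, we have $u=\gamma_1\circ\mathrm{pr}\circ\gamma_2$ in suitable frames. Here $\gamma_i\in\check G$, and $\mathrm{pr}$ is the projection onto the lowest weight space $V'\subset V$ of a nontrivial cocharacter.

The stabilizer of $V'$ contains a parabolic subgroup, so it is parabolic. It is proper, since the lowest weight is negative while a semisimple group has determinant one on every subrepresentation. But the image of $u$ is preserved by the monodromy of $\sigma$. This contradicts irreducibility.

So $c\ne0$, and $u/c$ is an isomorphism of torsors $\tau_x\to\sigma_x$. As $V$ is faithful, it intertwines the monodromies and extends uniquely to an isomorphism $\tau\cong\sigma$. This argument also applies over Artin rings. The zero locus of $\beta$ is therefore the reduced point $(\sigma,\mathrm{id})$, with no automorphisms.

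The cohomology sheaves of a Koszul complex are killed by the ideal of its zero locus. In our case they are thus finite dimensional vector spaces at this point. The top one is the fiber of $\mathcal O(m+r)$, which the coordinate $c$ trivializes. Applying $Rf_*$ proves the lemma. $\square$

### 4.2 The Hecke kernel

We now express $\kappa_\sigma$ through Hecke functors at the points $x_0=x$ and $(x_1,\dots,x_r)\in C^r$. For $J\subset\{1,\dots,r\}$ put
$$Q_J=A_{m+|J|}\ \boxtimes\ \mathop{\boxtimes}_{i\notin J}(U\otimes\mathcal J)\ \boxtimes\ \mathop{\boxtimes}_{i\in J}\delta_x .$$
This is a representation of $(\check G\times\check G)^{r+1}$ tensored with a Hodge module on $C^r$. The factor $A_{m+|J|}$ sits in slot $0$, and the slots $i\in J$ carry the trivial representation.

For $i\notin J$, define $Q_J\to Q_{J\cup\{i\}}$ as follows. Take the residue in $x_i$, fuse slot $i$ with slot $0$, and apply the multiplication $U\otimes A_k\to A_{k+1}$. These maps form a commutative cube on which the symmetric group $\mathfrak S_r$ acts. Let $Q^\bullet$ be its total complex, in degrees $0,\dots,r$.

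We turn $Q^\bullet$ into a complex of $\mathcal R$-modules. The first copies of $\check G$ will give Satake sheaves. The second copies will be twisted by the universal $\lambda$-connection.

Consider the Hecke stack of pairs of bundles $F',F$ identified away from $D=x_0+\dots+x_r$. Only a bounded part of it will occur. Choose a faithful representation of $G$, with associated vector bundles $\mathcal E'$ and $\mathcal E$. For large $k$, recording the image of $\mathcal E'$ in $\mathcal E(kD)/\mathcal E(-kD)$ embeds this bounded part as a closed substack of a Grassmann bundle $\mathcal Y$ over $\mathrm{Bun}\times C^r$. The map
$$q:\mathcal Y\to\mathrm{Bun}$$
remembering $F$ is smooth, projective and $\mathfrak S_r$-invariant.

Each $Q_J$ is a sum of objects $(U'\boxtimes U'')\otimes\mathcal I$, with $U',U''\in\mathrm{Rep}(\check G^{r+1})$ and $\mathcal I$ a Hodge module on $C^r$. To such an object we attach the $\mathcal R$-module
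$$\operatorname{Rees}\big((\mathcal S_{U'}\,\widetilde\boxtimes\,\mathcal W)\otimes\mathcal I\big)\otimes U''_{\rm univ} \tag{4.3}$$
on $\mathcal Y$, parametrized by $\mathrm{Hod}$. Here $\mathcal S_{U'}$ is the Satake sheaf, $\widetilde\boxtimes$ is the twisted external product with $\mathcal W$ placed at $F'$, and $U''_{\rm univ}$ is the bundle with $\lambda$-connection on $C^r$ associated with $U''$.

Satake sheaves are universally locally acyclic over $C^r$. So the expression inside the Rees construction is a single mixed Hodge module, and it is exact in $\mathcal I$.

The fusion isomorphisms of Satake sheaves respect Hodge structures, since the multiplicity spaces are of Tate type [RS]. We suppress Tate twists, which affect only the grading of Rees modules. Normalizing the Satake sheaves to weight zero may require half a twist, but it does so uniformly over each component of $\mathrm{Bun}$.

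The maps of the cube induce maps of the modules (4.3). For residues this is clear. A fusion map goes between direct images from the divisor $x_i=x$. On that divisor, both the Satake sheaves and the bundles $U''_{\rm univ}$ depend only on the tensor product of slots $0$ and $i$. The projection formula then gives the required map.

We obtain a $\mathbb G_m$-equivariant complex $\mathcal Q^\bullet$ of holonomic $\mathcal R$-modules on $\mathcal Y$, with terms flat over $\mathrm{Hod}$.

**Lemma 4.2.** *The complex $\mathcal Q^\bullet$ is exact in positive degrees, and remains so after any base change.*

**Proof.** Filter the cube by applying (4.2) in each variable. The graded pieces are indexed by subsets $L\subset\{1,\dots,r\}$. The piece for $L$ has $U\otimes\mathcal J'$ in the slots outside $L$ and $\delta_x$ in the slots of $L$. After fusion, it has in slot $0$ the cube of representations
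$$\big\{\,U^{\otimes(L-J)}\otimes A_{m+|J|}\,\big\}_{J\subset L}.$$
Its total complex consists of the global sections of $[U\otimes\mathcal O\to\mathcal O(1)]^{\otimes L}(m)$, which is a resolution of $\Omega^{\otimes L}(m)$. By (4.1) it is exact in positive degrees. Complexes of representations split, so this exactness is preserved by the construction (4.3) and by base change. $\square$

### 4.3 The family

By the Künneth formula and (4.1), twisting the second copies of $\check G$ by $\sigma$ gives
$$\mathrm{Loc}(Q_{J,\sigma})=\mathbb E^{\otimes(r-|J|)}\otimes f_*\mathcal O(m+|J|).$$
These are vector bundles, and the maps between them are induced by $\beta$. Thus $\mathrm{Loc}(Q^\bullet_\sigma)$ is the direct image of $[\mathbb E\to\mathcal O(1)]^{\otimes r}(m)$. Let $\varepsilon$ be the character of $\mathfrak S_r$ that cuts out its exterior power. Define
$$\mathcal K=(q_+\mathcal Q^\bullet)^\varepsilon .$$
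This is a bounded complex of $\mathcal R$-modules on $\mathrm{Bun}$ with holonomic cohomology.

By (L1), $\mathcal K_\sigma$ is a fixed shift of $\kappa_\sigma\star\mathcal W$. Lemmas 3.1 and 4.1, together with (L3), give an integer $e$ independent of $\sigma$ such that
$$H^i(\mathcal K_\sigma)=0\quad(i>e),\qquad H^e(\mathcal K_\sigma)\cong\mathcal F_\sigma. \tag{4.4}$$
The isomorphism is $\operatorname{Aut}(\sigma)$-equivariant. We set
$$\boxed{\ \mathcal P=H^e(\mathcal K).\ }$$

**Proposition 4.3.** *The formation of $\mathcal P$ commutes with base change. For every irreducible $\sigma$ we have $\mathcal P_\sigma\cong\mathcal F_\sigma$ and $\ell_\sigma^*\mathcal P\cong\mathrm{Tw}(\mathcal F_\sigma)$.*

**Proof.** Along $\ell_\sigma$, each $U''_{\rm univ}$ is the family of $\lambda$-connections of a harmonic bundle on $C^r$. By (T3) and (T4), the terms of $\ell_\sigma^*\mathcal Q^\bullet$ underlie twistor modules.

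The differentials are morphisms of twistor modules. Indeed, they are built from morphisms of Hodge modules and from maps between the fibers at $x$ of harmonic bundles, induced by maps of representations. The group $\mathfrak S_r\times\operatorname{Aut}(\sigma)$ also acts by morphisms of twistor modules.

By Lemma 4.2 and (T1), the complex resolves a single twistor module. By (T3), every $H^i(\ell_\sigma^*\mathcal K)$ underlies a twistor module. These modules are flat over $\mathbb C$, so their fibers are the cohomology modules of the fibers of $\mathcal K$. For $i>e$ they vanish, by (4.4) and faithfulness.

Every point of $M$ lies on a twistor line. Every point with $\lambda\ne0$ rescales to a point with $\lambda=1$. Hence all closed fibers of $\mathcal K$ lie in degrees $\le e$. Applying Lemma 2.1(1) to the top cohomology shows that $\mathcal K$ itself lies in degrees $\le e$. Therefore $\mathcal P$ commutes with base change.

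It follows that $\ell_\sigma^*\mathcal P$ underlies a twistor module with $\mathcal D$-module $\mathcal F_\sigma$. Decompose it under $\operatorname{Aut}(\sigma)$. The multiplicity module of $\chi$ has the simple $\mathcal D$-module $\mathcal F_{\sigma,\chi}$. Its weight filtration descends from the charts to $\mathrm{Bun}$, so it has only one step. The module is thus pure, and (T2) identifies it with $\mathrm{Tw}(\mathcal F_{\sigma,\chi})$. $\square$

**Proposition 4.4.** *The cycle $\mathrm{CC}(\mathcal P_t)$ is locally constant on $\mathrm{Hod}$, and $\mathcal P$ is flat over $\mathrm{Hod}$.*

**Proof.** Work on a connected étale chart $S$ of $\mathrm{Hod}$. The locus $\lambda\ne0$ in $S$ is connected, so the cycle is constant there by (L4).

A point $E$ with $\lambda=0$ lies on a twistor line, along which $\mathcal P$ is flat. By Lemma 2.1(2), the cycle at $E$ equals the cycle at nearby points of that line.

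It remains to check the last hypothesis of Lemma 2.1(3). For $\lambda(t)\ne0$ it is Bernstein's inequality. For $\lambda(t)=0$ it holds because $\mathcal P_E$ is $\mathrm{Dol}(\mathcal F_\sigma)$, which is Cohen–Macaulay of pure dimension. $\square$

## 5. Abelianization

### 5.1 Cameral data

Let $\Lambda$ be the cocharacter lattice of $T$ and $W$ the Weyl group. A point $b\in B$ defines a cameral curve $\widetilde C_b\subset\mathfrak t^*\otimes T^*C$. Each $\nu\in\Lambda$ gives a map $\nu:\widetilde C_b\to T^*C$. Its image $\Gamma_\nu(b)$ depends only on the orbit $W\nu$.

For $b\in B^\diamond$ we use the following facts from [DP12] and [CZ, §3].

- The curve $\widetilde C_b$ is smooth and connected. The fiber $h^{-1}(b)$ is smooth, with one connected component for each element of $\pi_1(G)$, the set of components of $\mathrm{Bun}$. Each is a gerbe over an abelian variety with tangent space $H^1(\widetilde C_b,\Lambda\otimes\mathcal O)^W$.
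- There are Abel–Jacobi maps $a_\nu:h^{-1}(b)\times\widetilde C_b\to h^{-1}(b)$. An unramified point $\tilde x$ diagonalizes the Higgs field on a formal disc, and $a_\nu(-,\tilde x)$ modifies the bundle by $z^\nu$ on that disc.
- On the unramified locus, $E\in M_b$ has an eigenline bundle $L_\nu(E)$ for each weight $\nu$ of $\check G$. Let $E_b$ be the point of the Hitchin section over $b$. Then $\mathcal L_{E_b}$ is trivial, and on this locus
$$a_\nu(\phi,-)^*\mathcal L_E\cong L_\nu(E)\otimes L_\nu(E_b)^{-1}\qquad(\phi\in h^{-1}(b)). \tag{5.1}$$

Conventions in the literature differ by the sign of the Higgs field and by the Chevalley involution. We fix the identification of the two Hitchin bases, and the sign of $\mathcal L$, so that the formulas of this section hold as written.

For $b\in B^\diamond$, distinct elements of $\Lambda$ give distinct maps $\widetilde C_b\to T^*C$. Indeed, the kernel is $W$-stable. If nonzero, it would contain a multiple of a coroot, and no coroot vanishes identically on $\widetilde C_b$. Consequently, different $W$-orbits give different curves $\Gamma_\nu(b)$. For regular $\mu$, the map $\widetilde C_b\to\Gamma_\mu(b)$ is birational.

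### 5.2 The Hecke correspondence

Let $\mu$ be regular and dominant. Consider the stack of triples $(F',F,x')$, with $x'\in C$ and $F'$ a modification of $F$ at $x'$ bounded by $\mu$. Its strata $H_\nu$ are indexed by the dominant $\nu\le\mu$. Let $H$ be its functorial resolution of singularities, with projections
$$\mathrm{Bun}\xleftarrow{\ p\ }H\xrightarrow{\ q\ }\mathrm{Bun}\times C,\qquad p=F',\quad q=(F,x').$$
For either projection, the stack being resolved is locally a product with a Schubert variety. By functoriality, $p$ and $q$ are smooth and $q$ is projective. By equivariance, $H$ is a locally trivial fibration over each stratum. It is an isomorphism over $H_\mu$.

The decomposition theorem and the eigensheaf property give
$$H^0q_+p^*\mathcal F_\sigma\cong\mathcal F_\sigma\boxtimes V'_\sigma,$$
where $V'$ is the sum of $V_\mu$ and of irreducible representations with smaller highest weights. Applying $\mathrm{Dol}$ and Proposition 4.3, we obtain for every $E\in M$
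$$H^0q_+p^*\mathcal P_E\cong\mathcal P_E\boxtimes\mathcal V'_E. \tag{5.2}$$
Here $\mathcal V'_E$ is the spectral sheaf on $T^*C$ of the Higgs bundle $V'(E)$. Both sides are algebraic sheaves on $\mathrm{Higgs}\times T^*C$. For the moment, the isomorphism is only analytic.

For $b\in B^\diamond$, define an open set $O\subset T^*C$ by removing:

- the cotangent fibers over the branch points of $\widetilde C_b$;
- the curves $\Gamma_\nu(b)$ for dominant $\nu<\mu$;
- the singular points of $\Gamma_\mu(b)$.

This set meets $\Gamma_\mu(b)$ in a dense open subset.

**Lemma 5.1.** *Let $\mathcal G$ be a coherent sheaf on $\mathrm{Higgs}$.*

1. *If $(\phi,\xi)$ lies in the support of $q_+p^*\mathcal G$, then $h(\phi)\in h(\operatorname{Supp}\mathcal G)$, and $\xi\in\Gamma_\nu(h(\phi))$ for some dominant $\nu\le\mu$.*
2. *Suppose that $\mathcal G$ is set-theoretically supported on $h^{-1}(b)$, with $b\in B^\diamond$. Over $\mathrm{Higgs}^\diamond\times O$, the complex $q_+p^*\mathcal G$ is the direct image of the sheaf $a_\mu^*\mathcal G\otimes\omega_q$ from the universal cameral curve, under $(\phi,\tilde x)\mapsto(\phi,\mu(\tilde x))$.*

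**Proof.** (1) By (2.1), there are a point of $H$ and a covector $\phi'\in\operatorname{Supp}\mathcal G$ with $p^*\phi'=q^*(\phi,\xi)$. If the point lies over $H_\nu$, local triviality shows that the same relation holds on $H_\nu$.

The tangent space of $H_\nu$ with $x'$ fixed is $H^1(C,\mathfrak g_F\cap\mathfrak g_{F'})$. By Serre duality, the relation in these directions says that $\phi=\phi'$ away from $x'$. In particular $h(\phi)=h(\phi')$.

For the remaining direction, fix $F$ and a trivialization near $x'$ in which the modification is $(z-x')^\nu$, and move $x'$. The resulting deformation of $F'$ is represented, up to our sign convention, by the cocycle $\nu/(z-x')$. Taking the residue gives
$$\xi=\langle\nu,\phi(x')\rangle .$$
Since $\phi$ is regular on both bundles, $\phi(x')$ lies in the parabolic subalgebra defined by the modification. Conjugating the semisimple part of its Levi component into $\mathfrak t^*$ gives a point $\tilde x$ of the cameral curve with $\xi=\nu(\tilde x)$.

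(2) By the proof of (1), only the stratum $H_\mu$ contributes over $O$. There (2.1) is computed by the Koszul complex of the section $p^*\phi'|_{T_q}$ on $H_\mu\times_{\mathrm{Bun}}\mathrm{Higgs}$.

Fix $(F',\phi',x')$, so that the remaining variable runs over an orbit in the affine Grassmannian. The section records the polar part of $\phi'$ with respect to $F$. An invariant form and a local coordinate identify it with the vector field on the orbit generated by $\phi'\in\mathfrak g[[z]]$.

As $\phi'(x')$ is regular semisimple, we may assume that $\phi'\in\mathfrak t[[z]]$. The zeros of the vector field are then the $T$-fixed points of the orbit. They are nondegenerate, because the tangent spaces at these points are sums of root spaces, on which $\phi'$ acts invertibly.

The section is therefore transversal relative to $\mathrm{Higgs}\times C$, and its zero locus is étale over that base. Since $\mu$ is regular, the zero locus is the universal unramified cameral curve. On it, $\phi'=a_\mu(\phi,\tilde x)$ and $\xi=\mu(\tilde x)$. By relative transversality, the Koszul complex resolves the restriction of $p^*\mathcal G$ to this locus. $\square$

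### 5.3 The modular spectral cover

**Proposition 5.2.** *Let $E\in M$ lie over $b\in B^\diamond$. Then $\mathcal P_E$ is a line bundle on $h^{-1}(b)$, and $\mathrm{CC}(\mathcal P_E)=[h^{-1}(0)]$.*

**Proof.** *Support.* Let $\phi\in\operatorname{Supp}\mathcal P_E$ and $b'=h(\phi)$. By (5.2) and Lemma 5.1(1),
$$\Gamma_\mu(b)\subset\bigcup_{\nu\le\mu}\Gamma_\nu(b')$$
for every regular dominant $\mu$.

Over a very general point of $C$, choose points $s\in\widetilde C_b$ and $s'\in\widetilde C_{b'}$. View them as homomorphisms $\Lambda\to\mathbb C$. By §5.1, $s$ is injective. For each regular $\mu\in\Lambda$, the inclusion above gives $s(\mu)=s'(\nu)$ for some $\nu\in\Lambda$ in the convex hull of $W\mu$.

Regular elements generate $\Lambda$, so $s(\Lambda)\subset s'(\Lambda)$. Comparing ranks shows that $s'$ is injective. Thus $s=s'\circ A$ for an injective endomorphism $A$ of $\Lambda$, and $A\mu$ lies in the convex hull of $W\mu$ for regular $\mu$.

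It follows that $A$ does not increase a $W$-invariant Euclidean norm. Since $|\det A|\ge1$, it is orthogonal. Hence $A\mu\in W\mu$ for all regular $\mu$. A lattice is not covered by finitely many proper subspaces, so $A\in W$. Therefore $b$ and $b'$ agree at very general points of $C$, and $b=b'$.

*Multiplicity.* The sheaf $\mathcal P_E$ has pure dimension $d$, so its support is a union of components of $h^{-1}(b)$. Let $n_c\ge0$ be its generic length along the component labeled by $c\in\pi_1(G)$.

Compare the two sides of (5.2) along the product of this component with $\Gamma_\mu(b)$. By Lemma 5.1(2), the left side has length $n_{c+\mu}$. The weight $\mu$ occurs once in $V'$, so the right side has length $n_c$. Regular dominant elements represent every class in $\pi_1(G)$. Hence all the $n_c$ equal one number $n_0$.

Since $h$ is flat and homogeneous, $\mathrm{CC}(\mathcal O_{h^{-1}(b)})=[h^{-1}(0)]$. If $\sigma$ corresponds to $E$, Proposition 4.4 gives
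$$\mathrm{CC}(\mathcal F_\sigma)=\mathrm{CC}(\mathcal P_E)=n_0\,[h^{-1}(0)].$$
By (L4), $n_0=1$.

Finally, a Cohen–Macaulay sheaf of generic length one has no embedded components, so it is killed by the reduced ideal of its support. That support is smooth, so the sheaf is a line bundle on it. $\square$

## 6. Proofs of the main results

### 6.1 Theorems 1–3

**Proof of Theorem 1.** Flatness and part (a) are Propositions 4.3 and 4.4.

*Part (b).* The sheaf $\mathcal P^{\rm Dol}$ on $\mathrm{Higgs}\times M$ is flat over the smooth stack $M$, with Cohen–Macaulay fibers of dimension $d$. So it is Cohen–Macaulay of dimension $3d=\dim Z$.

By Proposition 5.2, the equations of $Z$ kill its fibers over the dense open substack $M^\diamond$. By generic flatness they kill $\mathcal P^{\rm Dol}$ over a dense open substack of $M$. Flatness over $M$ then shows that they kill it everywhere. Thus $\mathcal P^{\rm Dol}$ is a maximal Cohen–Macaulay sheaf on $Z$.

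On $Z^\diamond$ it is flat over $M^\diamond$ with invertible fibers, so it is a line bundle. The map $Z\to\mathrm{Higgs}$ has fibers of dimension $d$. A maximal Cohen–Macaulay sheaf on $Z$ is therefore flat over the smooth locus of $\mathrm{Higgs}$.

*Part (c).* Fix $b\in B^\diamond$, a regular dominant $\mu$, and $\phi\in h^{-1}(b)$. Put $\alpha=a_\mu(\phi,-):\widetilde C_b\to h^{-1}(b)$.

Restrict (5.2) to $\{\phi\}\times T^*C$. Both sides become algebraic sheaves with compact support, so the isomorphism is now algebraic, by GAGA. By Lemma 5.1(2),
$$\alpha^*\mathcal P_E\otimes\omega_q\cong L_\mu(E)$$
on a nonempty Zariski open subset of $\widetilde C_b$. Neither this subset nor the restriction of $\omega_q$ to it depends on $E\in M_b$.

Comparing with (5.1), we find that the restriction of $\alpha^*(\mathcal P_E\otimes\mathcal L_E^{-1})$ to this subset is independent of $E$. So this line bundle takes only countably many values in $\operatorname{Pic}(\widetilde C_b)$. It varies algebraically with $E$, and is therefore locally constant on $M_b$.

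The curve $\alpha(\widetilde C_b)$ generates the abelian variety underlying the component that contains it. Indeed, the induced map from the Jacobian has differential
$$\eta\longmapsto\sum_{w\in W}w\mu\otimes w\eta ,$$
which is onto $H^1(\widetilde C_b,\Lambda\otimes\mathcal O)^W$ because $W\mu$ spans $\Lambda\otimes\mathbb C$. So $\alpha^*$ has finite kernel on $\operatorname{Pic}^0$. By varying $\phi$ we reach every component of $h^{-1}(b)$. It follows that $\mathcal N=\mathcal P_E\otimes\mathcal L_E^{-1}$ is locally constant in $E\in M_b$.

It remains to consider the component of the Hitchin section, for which $\mathcal N=\mathcal P_{E_b}$. Let $\sigma$ correspond to $E_b$, and let $\iota$ be the pinned Chevalley involution of $\check G$.

Verdier duality takes eigensheaves with eigenvalue $\sigma$ to eigensheaves with eigenvalue $\iota\sigma$. By (L2), $\mathbb D\mathcal F_\sigma$ is a sum of copies of $\mathcal F_{\iota\sigma}$. By (L4) there is exactly one copy.

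The Higgs bundle of $\iota\sigma$ is $\iota E_b\cong(-1)\cdot E_b$. So $\mathbb G_m$-equivariance gives $\mathrm{Dol}(\mathbb D\mathcal F_\sigma)\cong(-1)^*\mathcal N$. The normal bundle of $h^{-1}(b)$ is trivial, so (2.2) gives
$$\mathrm{Dol}(\mathbb D\mathcal F_\sigma)\cong(-1)^*\big(\mathcal N^{-1}\otimes\pi^*K^{-1}\big).$$
Comparing the two and using GAGA on the proper stack $h^{-1}(b)$, we get $\mathcal N^{\otimes2}\cong\pi^*K^{-1}$. $\square$

**Proof of Theorem 2.** Set $\lambda=0$ in Theorem 1(a). The singular support of $\mathcal F_\sigma$ is nilpotent, so $\mathcal F_\sigma$ is a local system over the very stable locus. The last assertion is then (T2). $\square$

**Proof of Theorem 3.** By Proposition 4.4, $\mathrm{CC}(\mathcal F_\sigma)=\mathrm{CC}(\mathcal P_E)$, and this cycle is locally constant in $E\in M$. The substack $M^\diamond$ is dense in $M$, so Proposition 5.2 applies. $\square$

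### 6.2 Uniqueness of the extension

The following supplement is not used above. It shows that the sheaves $\mathcal P_E$ over singular fibers are determined by the line bundle on $Z^\diamond$.

**Proposition 6.1.** *Suppose that $g\ge3$, or that $G$ has no simple factor of type $A_1$. Then $Z$ is normal. Over each connected component of $\mathrm{Higgs}$, any reflexive extension of $\mathcal P^{\rm Dol}|_{Z^\diamond}$ differs from $\mathcal P^{\rm Dol}$ by a line bundle pulled back from $M$.*

**Proof.** It suffices to show that, on each component of $\mathrm{Higgs}$, the fibers of $h$ are integral outside codimension two in $B$. Granting this, $Z$ is a local complete intersection that is regular in codimension one, so it is normal. Moreover, every prime divisor outside $Z^\diamond$ is then pulled back from a prime divisor of $M$. Two reflexive extensions of a line bundle on $Z^\diamond$ differ by a combination of these divisors.

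Evaluating at two general points of $C$ shows that, outside codimension two, $b$ is generically regular semisimple. For such $b$, the regular Higgs fields are dense in $h^{-1}(b)$ and form a torsor under a smooth Picard stack [Ng, 4.3.3, 4.16.1]. The density argument there needs the fibers to be equidimensional, which in our setting follows from flatness of $h$.

The fiber is thus reduced, and its irreducible components are indexed by the component group of this Picard stack. That group is $\pi_1(G)$ unless $b$ comes from the Hitchin base of a proper endoscopic group $G'$ over $C$ [Ng, 4.10.3, 6.3.3].

Write $\dim G-\dim G'=2k$, and let $z$ be the dimension of the center of $G'$. Then $k\ge1$ and $k\ge z$. By Riemann–Roch, the Hitchin base of $G'$ has dimension at most $(g-1)\dim G'+z$. Its image in $B$ therefore has codimension at least $2(g-1)k-z$. This is at least $2$ unless $g=2$ and $k=z=1$. In that case one root is not in the span of the roots other than itself and its negative, so $G$ has a factor of type $A_1$. $\square$

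## 7. Summary

The single formula $\mathcal P=H^e(q_+\mathcal Q^\bullet)^\varepsilon$ defines a flat algebraic family over the stable $\lambda$-connections. At $\lambda=1$ it gives the Hecke eigensheaves, by the Koszul description of a point of $\mathrm{Flat}$. Along twistor lines it gives their pure twistor modules, since each operation in the formula preserves twistor modules. At $\lambda=0$ it is a Cohen–Macaulay sheaf, and the Hecke property identifies it with the Poincaré bundle on the smooth Hitchin fibers. Thus non-abelian Hodge theory carries the eigensheaf of every irreducible flat bundle to the Fourier–Mukai transform of the corresponding Higgs bundle.

## References

[A] D. Arinkin, *Autoduality of compactified Jacobians for curves with plane singularities*, J. Algebraic Geom. 22 (2013).

[AGKRRV] D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum, Y. Varshavsky, *The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support*, arXiv:2010.01906.

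[BD] A. Beilinson, V. Drinfeld, *Quantization of Hitchin's integrable system and Hecke eigensheaves*, manuscript.

[BZN] D. Ben-Zvi, D. Nadler, *Betti geometric Langlands*, Proc. Sympos. Pure Math. 97.2 (2018).

[CZ] T.-H. Chen, X. Zhu, *Geometric Langlands in prime characteristic*, Compos. Math. 153 (2017).

[DG] V. Drinfeld, D. Gaitsgory, *Geometric constant term functor(s)*, Selecta Math. 22 (2016).

[DP09] R. Donagi, T. Pantev, *Geometric Langlands and non-abelian Hodge theory*, Surv. Differ. Geom. 13 (2009).

[DP12] R. Donagi, T. Pantev, *Langlands duality for Hitchin systems*, Invent. Math. 189 (2012).

[DP22] R. Donagi, T. Pantev, *Parabolic Hecke eigensheaves*, Astérisque 435 (2022); arXiv:1910.02357.

[DPS] R. Donagi, T. Pantev, C. Simpson, *Twistor Hecke eigensheaves in genus 2*, arXiv:2403.17045.

[FGV] E. Frenkel, D. Gaitsgory, K. Vilonen, *On the geometric Langlands conjecture*, J. Amer. Math. Soc. 15 (2002).

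[FR] J. Færgeman, S. Raskin, *Non-vanishing of geometric Whittaker coefficients for reductive groups*, arXiv:2207.02955.

[Gi] V. Ginzburg, *Isospectral commuting variety, the Harish-Chandra $\mathcal D$-module, and principal nilpotent pairs*, Duke Math. J. 161 (2012).

[GLC] D. Arinkin, D. Beraldo, J. Campbell, L. Chen, J. Færgeman, D. Gaitsgory, K. Lin, S. Raskin, N. Rozenblyum, *Proof of the geometric Langlands conjecture II–V*, arXiv:2405.03648, 2409.07051, 2409.08670, 2409.09856.

[GR] D. Gaitsgory, S. Raskin, *Proof of the geometric Langlands conjecture I: construction of the functor*, arXiv:2405.03599.

[Li] M. Li, *The Poincaré line bundle and autoduality of Hitchin fibers*, arXiv:2005.01396.

[Ma] E. Markman, *Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces*, J. Reine Angew. Math. 544 (2002).

[Mo07] T. Mochizuki, *Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules I, II*, Mem. Amer. Math. Soc. 185 (2007).

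[Mo15] T. Mochizuki, *Mixed twistor $\mathcal D$-modules*, Lecture Notes in Math. 2125 (2015).

[MRV] M. Melo, A. Rapagnetta, F. Viviani, *Fourier–Mukai and autoduality for compactified Jacobians II*, Geom. Topol. 23 (2019).

[Ng] B. C. Ngô, *Le lemme fondamental pour les algèbres de Lie*, Publ. Math. IHÉS 111 (2010).

[NY] D. Nadler, Z. Yun, *Spectral action in Betti geometric Langlands*, Israel J. Math. 232 (2019).

[PT] T. Pădurariu, Y. Toda, *The Dolbeault geometric Langlands conjecture via limit categories*, arXiv:2508.19624.

[Ra] S. Rayan, *A proof of the Gaitsgory–Raskin characteristic cycle identity in geometric Langlands for central quotients of $\mathrm{SL}_n$*, arXiv:2612.51055.

[RS] T. Richarz, J. Scholbach, *The motivic Satake equivalence*, Math. Ann. 380 (2021).

[Sa] C. Sabbah, *Polarizable twistor $\mathcal D$-modules*, Astérisque 300 (2005).

[Si] C. Simpson, *The Hodge filtration on nonabelian cohomology*, Proc. Sympos. Pure Math. 62.2 (1997).

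[To] Y. Toda, *A proof of Dolbeault geometric Langlands for $\mathrm{GL}_2$ with reduced spectral curves*, arXiv:2602.09359; *The Dolbeault geometric Langlands correspondence for type A groups beyond the elliptic locus*, arXiv:2606.28878.

[Tu] S. Tubach, *Mixed Hodge modules on stacks*, arXiv:2407.02256.
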